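\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Da{\Lambda^\alpha}
\def\ue{u^\varepsilon}
\def\eps{\varepsilon}
\def\Hm{\mathcal{H}}
\def\U{\mathbf{U}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Singular set for the fractal Burgers equation]
{Singular set and shocks of solutions to the multidimensional supercritical fractal Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singularities of potential solutions of
$u_t+(-\Delta)^{\alpha/2}u+\nabla|u|^2/2=0$ in $\R^d$, for $0<\alpha<1$ and
arbitrary bounded initial data. If $3/4\le\alpha<1$, the solution is smooth in
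space outside a closed subset of space-time whose $d$-dimensional Hausdorff
measure is locally finite. This dimension is optimal. For every
$\alpha\in(0,1)$, near almost every jump point, the singular set is a single
hypersurface of class $C^{1,1-\alpha}$, and on each side of it the solution has
a cusp whose coefficient depends only on $\alpha$. Both statements are false
for the nonviscous Burgers equation.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the regularity of solutions to the fractal Burgers
equation in dimension $d\ge1$,
\begin{eqnarray}
&&u_t+\Da u+\tfrac12\nabla|u|^2=0,\quad x\in\R^d,\ t>0,\label{eq}\\
&&u(x,0)=u_0(x).\label{ini}
\end{eqnarray}
Here $u(x,t)\in\R^d$, the operator $\Da$ has symbol $|\xi|^\alpha$, and
$0<\alpha<1$. Our only assumption on the initial datum is that
\begin{equation}\label{as}
u_0\ \mbox{is a gradient and}\ M\equiv\|u_0\|_\infty<+\infty .
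\end{equation}
Solutions are understood as vanishing viscosity limits
(Definition~\ref{def:sol}). For $d=1$ they are the entropy solutions of
\cite{A07}. In general, \eqref{eq} is the equation for the gradient of a
solution to $h_t+\Da h+\frac12|\nabla h|^2=0$.

Alibaud, Imbert and Karch \cite{AIK} showed, for $d=1$ and data close to an
increasing step, that the nonlinearity is negligible at large times when
$\alpha<1$. This reflects the invariance of \eqref{eq} under
\begin{equation}\label{scal}
u\mapsto r^{\alpha-1}u(rx,r^\alpha t).
\end{equation}
At small scales, the same invariance makes the diffusion negligible for
solutions of size one. One could thus expect their local structure to be as bad
as for the nonviscous equation. Our purpose is to show that it is much better.

A point $(x,t)$ with $t>0$ is called {\it regular} if all the space derivatives
of $u$ are bounded in a space-time neighborhood of it. By \eqref{eq}, they are
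then Lipschitz-continuous in time as well. The other points form the {\it
singular set} $\Sigma$, which is closed in $\R^d\times(0,+\infty)$. We set
$\Sigma_t=\{x:(x,t)\in\Sigma\}$.

\subsection{Known results}
For $\alpha>1$ solutions are smooth \cite{DGV,DI}, and no shock forms for
$\alpha=1$ either \cite{KNS,DDL,Si}. For $\alpha<1$, initial jumps can persist
and smooth solutions can blow up \cite{ADV,KNS,DDL}. The first singularity of
particular solutions is described in \cite{CMP,OP}. Regularity returns after a
finite time \cite{CCS,K}. These works do not describe $\Sigma$ at intermediate
times. For the supercritical quasi-geostrophic equation, Colombo and Haffter
\cite{CH} bounded the dimension of the singular set in the spirit of
\cite{CKN}.

For first order equations, results on the closed set $\Sigma$ need smooth data.
Examples are Schaeffer's theorem on generic piecewise smoothness \cite{Sc} and
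the theorem of Li and Nirenberg \cite{LN} on the finite measure of the singular
set. With rough data one still has $SBV$ regularity \cite{BDR}, but the shocks
may be dense \cite{Sin}.

\subsection{Main results}
The main results are Theorems~\ref{thm:size} and~\ref{thm:shock}. We first
state the two estimates on which they rest. The first one involves a single
ball at a single time, although the equation is nonlocal. By $\osc$ we mean the
essential oscillation.

\begin{theorem}{\bf (Regularity criterion)}\label{thm:crit}\\
Let $0<\alpha<1$. There is $c_*=c_*(d,\alpha)>0$ such that $(x,t)$ is regular as
soon as, for some $r>0$,
$$
r^\alpha\le c_*t\quad\mbox{and}\quad \osc_{B_r(x)}u(t)\le c_*r^{1-\alpha}.
$$
\end{theorem}

For each $t>0$, the space-time gradient
$$
\U_t\equiv\big(\nabla u(t),\,-\tfrac12\nabla|u(t)|^2-\Da u(t)\big)
$$
is a Radon measure on $\R^d$ with values in the $d\times(d+1)$ matrices, which
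we equip with the Euclidean norm. Its {\it excess} in a ball $B$, in the sense
of De Giorgi, is $E_t(B)\equiv|\U_t|(B)-|\U_t(B)|$.

\begin{theorem}{\bf (Excess estimate)}\label{thm:exc}\\
Let $0<\alpha<1$. For all $0<t_1<t_2$, the function
$$
\mathcal D(t)\equiv\int_{B_2}\int_0^1\frac{E_t(B_r(x))}{r^{d+1+\alpha}}\,dr\,dx
$$
satisfies $\int_{t_1}^{t_2}\mathcal D(t)\,dt\le C(d,\alpha,M,t_1,t_2)$.
\end{theorem}

\begin{theorem}{\bf (The singular set has codimension one)}\label{thm:size}\\
Let $d\ge1$ and $3/4\le\alpha<1$, and let $u$ be a solution to
\eqref{eq}--\eqref{as}. For every ball $B\subset\R^d$ of radius one and all
$0<t_1<t_2$,
\begin{equation}\label{size}
\Hm^d\big(\Sigma\cap(B\times[t_1,t_2])\big)
+\int_{t_1}^{t_2}\Hm^{d-1}(\Sigma_t\cap B)\,dt\le C(d,\alpha,M,t_1,t_2).
\end{equation}
Moreover, $\Sigma_t$ is countably $\Hm^{d-1}$-rectifiable for almost every $t$.
\end{theorem}

\begin{rem}
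\begin{enumerate}
\item The dimensions in \eqref{size} are optimal. Indeed, \cite{ADV} gives
solutions in dimension one which keep a jump during an interval of time, and
these are planar solutions in every dimension.
\item Theorem~\ref{thm:crit} and a covering argument would only give the
dimension $d-\alpha$ for $\Sigma_t$. To reach $d-1$, one has to prevent
singular points from piling up in the normal direction.
\item For $1/2<\alpha<3/4$, our proof gives \eqref{size} with the dimensions
$d+3-4\alpha$ and $d+2-4\alpha$. We do not know whether
Theorem~\ref{thm:size} itself holds for $\alpha<3/4$.
\end{enumerate}
\end{rem}

\subsection{Properties of shocks}
Solutions belong to $BV_{loc}(\R^d\times(0,+\infty))$. Let $J\subset\Sigma$ be
the approximate jump set of $u$, see \cite{AFP}. The next result covers the whole
supercritical range.

\begin{theorem}{\bf (Regularity and universal profile of shocks)}\label{thm:shock}\\
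Let $d\ge1$ and $0<\alpha<1$, and let $u$ be a solution to
\eqref{eq}--\eqref{as}. Then $\Hm^d$-almost every point of $J$ has a
neighborhood in which the following properties hold.
\begin{itemize}
\item[p1.] {\rm (Isolation)} $\Sigma=J$, and this set is a hypersurface of class
$C^{1,1-\alpha}$.
\item[p2.] {\rm (One-sided regularity)} On each side, $u$ is of class
$C^{1-\alpha}$ in $(x,t)$ up to this hypersurface.
\item[p3.] {\rm (Cusp)} Let $(x,t)\in\Sigma$, let $u_\pm$ be the two traces at
this point, and let $e=(u_--u_+)/|u_--u_+|$. As $s\downarrow0$,
$$
u(x\pm se,t)=u_\pm\mp\frac{2\,\Gamma(\alpha)\sin(\pi\alpha/2)}{\pi(1-\alpha)}\,
s^{1-\alpha}\,e+o(s^{1-\alpha}).
$$
\end{itemize}
\end{theorem}

By p3, the exponent in p2 is optimal. We do not know whether
$\Hm^d(\Sigma\setminus J)$ can be positive.

\subsection{Origin of the exponent $3/4$ and of the methods}
By Theorem~\ref{thm:crit}, a ball of radius $r$ centered on $\Sigma_t$ carries a
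mass at least of order $r^{d-\alpha}$ of $|\nabla u|$. Two parallel singular
sheets at distance $r$ should then have speeds which differ by $r^{1-\alpha}$.
This creates an excess $r^{d-\alpha}r^{2-2\alpha}$ and contributes
$r^{d+2-4\alpha}$ to $\mathcal D$. This contribution dominates the area
$r^{d-1}$ of the additional sheet exactly when $\alpha\ge3/4$.

Several ideas come from earlier work. The total variation of $\U_t$ is a
multidimensional version of the length functional of Bianchini and Bressan
\cite{BB}. Balls that follow the flow are used in \cite{CH}, and the sign
properties \eqref{psi} of a bump function are used in \cite{CCS,Si}. The proof
of Proposition~\ref{prop:smooth} is a local form of the bootstrap of Constantin
and Wu \cite{CW}. A cusp independent of the strength of the shock appears in the
solutions to the Burgers--Hilbert equation built by Bressan and Zhang
\cite{BZ}.

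\subsection{Organization of the article}
Section~\ref{sec:sol} defines solutions and lists their basic properties.
Theorems~\ref{thm:crit}, \ref{thm:exc} and~\ref{thm:size} are proved in
Sections~\ref{sec:crit}, \ref{sec:exc} and~\ref{sec:size}.
Section~\ref{sec:shock} contains the proof of Theorem~\ref{thm:shock} and uses
only Sections~\ref{sec:sol} and~\ref{sec:crit}. Two technical lemmata are proved
in the appendix.

\section{Vanishing viscosity solutions for $0<\alpha<1$}\label{sec:sol}

\subsection{L\'evy--Khintchine's representation and notation}
We have
$$
\Da w(x)=\int\big(w(x)-w(x+y)\big)K(y)\,dy,
$$
where $K$ is the multiple of $|y|^{-d-\alpha}$ such that, for $|e|=1$ and $s>0$,
\begin{equation}\label{kappa}
\int_{y\cdot e>s}K(y)\,dy=\kappa_\alpha s^{-\alpha},\qquad
\kappa_\alpha\equiv\pi^{-1}\Gamma(\alpha)\sin(\pi\alpha/2).
\end{equation}
The kernel $p_\alpha(x,t)$ of the semi-group $S_\alpha(t)=e^{-t\Da}$ is smooth,
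has integral one, and is comparable to $t(t^{1/\alpha}+|x|)^{-d-\alpha}$.

Balls are open. We write $D=(\nabla,\partial_t)$ and
$\|w\|_{ul}=\sup_x\int_{B_1(x)}|w|$. We fix a radial, radially non-increasing
function $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. If $g$ is concave
on $B_1$ and $0<a<1$, then (see \cite[Section 6.3]{EG})
\begin{equation}\label{conc}
\|\nabla g\|_{L^\infty(B_a)}\le C_a\inf_{k\in\R}\int_{B_1}|g-k|
\le C'_a\int_{B_1}|\nabla g| .
\end{equation}

\subsection{Definition and basic properties}
For $\eps>0$, consider the regularized problem
\begin{equation}\label{eqe}
\ue_t+\Da\ue-\eps\Delta\ue+\tfrac12\nabla|\ue|^2=0,\qquad \ue(0)=u_0 .
\end{equation}

\begin{lemma}\label{lem:reg}
Under \eqref{as}, problem \eqref{eqe} has a unique bounded mild solution. It is
a gradient, it belongs to $C_b^\infty(\R^d\times(t_1,+\infty))$ for all $t_1>0$,
and
$$
|\ue|\le M,\qquad\nabla\ue\le t^{-1}\,{\rm Id}.
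$$
Moreover, $\sup_{t\ge t_1}\|D\ue(t)\|_{ul}\le C(d,\alpha,M,t_1)$ for all small
$\eps$.
\end{lemma}

The proof is given in the appendix. It follows that, as $\eps\to0$, the family
$\ue$ is relatively compact in $C((0,+\infty);L^1_{loc})$.

\begin{defin}\label{def:sol}
A \emph{solution} to \eqref{eq}--\eqref{as} is any limit of $\ue$ in
$C((0,+\infty);L^1_{loc})$ along a sequence $\eps\to0$.
\end{defin}

For $d=1$ this is the entropy solution, by \cite[Theorem 4.1]{AIK}. A solution
inherits the bounds of Lemma~\ref{lem:reg}, and \eqref{scal} maps solutions to
solutions. We shall work with the measure
$$
\mu_t\equiv 2d/t-\dv u(t).
$$
The field $u(t)-x/t$ is the gradient of a concave function. Hence
\begin{equation}\label{mu}
|\nabla u(t)|\le\mu_t,\qquad \mu_t\ge \frac dt,\qquad
\mu_t(B_r)\le C\Big(r^{d-1}\osc_{B_r}u(t)+\frac{r^d}t\Big),
\end{equation}
where the last bound follows from the divergence theorem. Conversely,
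\eqref{conc} and the Poincar\'e inequality give, for concentric balls and
$0<a<1$,
\begin{equation}\label{osc}
\osc_{B_{ar}}u(t)\le C_a\,r^{1-d}\mu_t(B_r).
\end{equation}

Let $\phi$ be smooth and compactly supported in $x$, and $C^1$ in $t$. For
$b\in\R^d$ we have $\int b\cdot\nabla\phi\,d\mu_t=\int(b\cdot u)\Delta\phi$,
because $u$ is a gradient. Taking the divergence of \eqref{eq}, we get for any
choice of $b=b(t)$
\begin{equation}\label{id}
\frac d{dt}\int\phi\,d\mu_t=\int(\phi_t+b\cdot\nabla\phi-\Da\phi)\,d\mu_t
+\frac12\int|u-b|^2\Delta\phi\,dx-\frac{2d}{t^2}\int\phi\,dx .
\end{equation}
Integrations by parts show that
\begin{equation}\label{ipp}
\int\Da\phi\,d\mu_t=\int(u-b)\cdot\nabla\Da\phi\,dx=\int\Da u\cdot\nabla\phi\,dx
\end{equation}
and that, if $|u-b|\le\eta$ near the support of $\phi(t)$, then
\begin{equation}\label{quad}
\frac12\Big|\int|u-b|^2\Delta\phi\,dx\Big|\le\eta\int|\nabla\phi|\,d\mu_t .
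\end{equation}

\section{Regularity criterion}\label{sec:crit}

Let $\psi(y)=\exp(-1/(1-|y|^2))$ for $|y|<1$, and $\psi=0$ elsewhere. There are
$a\in(1/2,1)$ and $c,C>0$ such that
\begin{equation}\label{psi}
\Delta\psi\ge0\ \mbox{ outside }B_a,\qquad
\Da\psi\le C\psi-c(1+|y|)^{-d-\alpha}.
\end{equation}
The first property is a direct computation. For the second one, observe that
$\Da\psi\le-c|y|^{-d-\alpha}$ on $\{|y|\ge1\}$. By continuity, $\Da\psi$ remains
negative near the unit sphere, and $\psi$ is bounded from below on the rest of
$B_1$. We define
$$
m_r(x,t)\equiv r^{\alpha-d}\int\psi\Big(\frac{y-x}r\Big)\,d\mu_t(y).
$$
This quantity is continuous in $(x,t)$, and \eqref{scal} turns $m_r$ into $m_1$.

\begin{prop}\label{prop:decay}
There are $m_*,\gamma,C_0>0$, depending only on $d$ and $\alpha$, such that
$m_r(z)\le m_*$ implies
$$
m_s(z)\le C_0(s/r)^\gamma\,m_r(z)\quad\mbox{for all }0<s\le r .
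$$
\end{prop}

\begin{proof}
By scaling, let $r=1$. Write $z=(x_0,t_0)$ and $m^0=m_1(z)$. Since
$m_1(x,t)\ge c/t$, we have $t_0\ge2$ if $m_*$ is small.

\medskip
{\it Step 1: smallness propagates backward in time.} Let $X$ solve $\dot X=b$,
$X(t_0)=x_0$, where $b(t)$ is the mean value of $u(t)$ on $B_{1/2}(X(t))$. Set
$$
m(t)=m_1(X(t),t),\qquad T(t)=\int(1+|y-X(t)|)^{-d-\alpha}\,d\mu_t(y).
$$
By \eqref{osc}, $|u-b|\le Cm$ on $B_a(X)$. We use \eqref{id} with
$\phi=\psi(\cdot-X)$. Thanks to \eqref{psi} and $t^{-2}\le Cm^2$, we obtain
$$
m'\ge cT-C(m+m^2).
$$
If $m_*$ is small, this gives
\begin{equation}\label{back}
\sup_{[t_0-1,t_0]}m+\int_{t_0-1}^{t_0}T\,dt\le Cm^0 .
\end{equation}

{\it Step 2: decay.} Let $0<\theta\le1/4$, $\chi_0=\chi(2\,\cdot)$ and
$G(y,t)=p_\alpha(y,\theta^\alpha+t_0-t)$. Take $\phi=(\chi_0G)(y,t)$ with
$y=x-X(t)$. Then
$$
\phi_t+b\cdot\nabla\phi-\Da\phi=\chi_0\Da G-\Da(\chi_0G)
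=\int\big(\chi_0(y')-\chi_0(y)\big)G(y',t)K(y-y')\,dy' .
$$
This is at most $C(1+|y|)^{-d-\alpha}$, with $C$ independent of $\theta$.
Indeed, for $|y'|\le1/8$ the function $|\chi_0(y')-\chi_0(y)|K(y-y')$ obeys this
bound, and $\int G=1$. For $|y'|>1/8$ we have $G\le C$, and the integral in $y'$
of the same function obeys this bound too.

Since $G(\cdot,t_0-1)\le C$, we deduce from \eqref{id} and \eqref{back} that
$$
\int\phi(t_0)\,d\mu_{t_0}\le Cm^0+C_\theta(m^0)^2 .
$$
Moreover $\psi(y/\theta)\le C\theta^d(\chi_0G)(y,t_0)$, so that
$m_\theta(z)\le C\theta^\alpha m^0+C_\theta(m^0)^2$. We choose $\theta$, and
then $m_*$, so that $m_\theta(z)\le m^0/2$. We conclude by iteration, using
$m_s\le\theta^{\alpha-d}m_r$ for $\theta r\le s\le r$.
\end{proof}

\begin{prop}\label{prop:smooth}
If $m_r(z)<m_*$ for some $r>0$, then $z$ is regular.
\end{prop}

\begin{proof}
The assumption holds in a neighborhood of $z$. By Proposition~\ref{prop:decay}
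and \eqref{osc}, there is a non-integer $\beta>1-\alpha$ such that, near $z$,
$u$ is bounded in $C^\beta$ with respect to $x$. In particular, $u$ is continuous
there. Set $\beta^*=\beta+\min\{\beta,1\}$. We show that, in a smaller
neighborhood, $\beta$ can be replaced by any non-integer exponent less than
$\beta^*-1+\alpha$. The gain $\min\{\beta,1\}-1+\alpha$ is positive and
non-decreasing in $\beta$, so the result follows by iteration.

Let $\varphi$ be a Schwartz function whose Fourier transform is supported in
$\{1/2\le|\xi|\le2\}$, and let $\varphi_s=s^{-d}\varphi(\cdot/s)$ for $s\le1$.
All the moments of $S_\alpha(\tau)\varphi$ vanish, and its Schwartz semi-norms
are $O(e^{-c\tau})$. For $(x_1,t_1)$ near $z$, let $X$ solve $\dot X=u(X,t)$,
$X(t_1)=x_1$, on an interval $[t_1-\tau_0,t_1]$ of fixed small length. With
$\phi=(S_\alpha(t_1-t)\varphi_s)(x-X(t))$, equation \eqref{eq} and the symmetry
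of $\nabla u$ give
$$
\frac d{dt}\int\phi\,u\,dx=\frac12\int|u-u(X,t)|^2\,\nabla\phi\,dx .
$$
By Taylor's formula and the boundedness of $u$, the function
$|u(X+y,t)-u(X,t)|^2$ is a polynomial in $y$ up to an error
$O(|y|^{\beta^*}+|y|^{2\beta})$ on $\R^d$. The right-hand side is thus
$O(s^{\beta^*-1}e^{-c(t_1-t)/s^\alpha})$. Integrating in time, we get
$$
\Big|\int\varphi_s(x-x_1)u(x,t_1)\,dx\Big|\le Cs^{\beta^*-1+\alpha}.
$$
We apply this to a Littlewood--Paley function and to its derivatives. Near $z$,
the dyadic blocks of $u$ then satisfy
$|\nabla^k\Delta_ju|\le C_k2^{j(k-\beta^*+1-\alpha)}$ for all $j,k\ge0$. This is
the announced H\"older bound.
\end{proof}

Theorem~\ref{thm:crit} follows from Proposition~\ref{prop:smooth} and the last
inequality in \eqref{mu}.

\section{Regularized problem and excess estimate}\label{sec:exc}

Write $\U_t=N\rho$, with $\rho=|\U_t|$ and $|N|=1$. Then
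\begin{equation}\label{E}
E_t(B)=\min_{|\nu|=1}\int_B(1-\nu\cdot N)\,d\rho
=\min_{|\nu|=1}\frac12\int_B|N-\nu|^2\,d\rho .
\end{equation}
In particular, $E_t(B)$ is non-decreasing in $B$. We denote by $\nu_B$ a
minimizer; it equals $\U_t(B)/|\U_t(B)|$ when $\U_t(B)\ne0$.

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
{\it Step 1: a differential inequality.} The matrix $U=D\ue$ satisfies
$$
U_t+\ue\cdot\nabla U+\Da U-\eps\Delta U=-(\nabla\ue)\,U .
$$
For $0<\delta\le1$, set $V=(\delta,U)$, $w=|V|$ and $n=V/w$. We take the scalar
product of the equation for $V$ with $n$. We have $n\cdot\Delta V\le\Delta w$ and
$$
n\cdot\Da V=\Da w+\mathcal G,\qquad
\mathcal G(x)\equiv\int\big(w(y)-n(x)\cdot V(y)\big)K(x-y)\,dy .
$$
As in \eqref{mu}, $|\nabla\ue|\le2d/t-\dv\ue$. Therefore
$$
w_t+\dv(w\ue)+\Da w-\eps\Delta w+\mathcal G\le\frac{2d}t\,w .
$$
We multiply by $\chi(\cdot/4)$ and integrate. Since $\|w(t)\|_{ul}\le C$ by
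Lemma~\ref{lem:reg}, we obtain $\int_{t_1}^{t_2}\int_{B_2}\mathcal G\le C$,
uniformly in $\eps$ and $\delta$. The integrand defining $\mathcal G$ is
non-negative, and $K(y)=c\int_{|y|}^\infty r^{-d-1-\alpha}dr$. Hence
$$
\mathcal G(x)\ge c\int_0^1\Big(\int_{B_r(x)}|V|-\Big|\int_{B_r(x)}V\Big|\Big)
\frac{dr}{r^{d+1+\alpha}} .
$$

{\it Step 2: passage to the limit.} Letting $\delta\to0$, Fatou's lemma gives the
result for the excess $E^\eps_t$ of $D\ue(t)$. For each $t>0$, the measures
$D\ue(t)$ converge weakly to $\U_t$ along the sequence of
Definition~\ref{def:sol}. Fix a ball $B$. Extract a subsequence which realizes
$\liminf E^\eps_t(B)$ and along which the minimizers in \eqref{E} converge to
some $\nu$. For $\phi\in C_c(B)$ with $0\le\phi\le1$, we get
$$
\liminf E^\eps_t(B)\ge\liminf\int\phi\,\big(|D\ue|-\nu\cdot D\ue\big)\,dx
\ge\int\phi\,(1-\nu\cdot N)\,d\rho .
$$
Thus $\liminf E_t^\eps(B)\ge E_t(B)$, and Fatou's lemma completes the proof.
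\end{proof}

\section{Size of the singular set for $\alpha>1/2$}\label{sec:size}

In this section $1/2<\alpha<1$ and times belong to $[t_1/2,2t_2]$. Constants
depend only on $d,\alpha,M,t_1,t_2$. The radius $r_0\le1/8$ is a small constant
of this kind, which will be reduced finitely many times.

\subsection{Peaks}
For $0<s\le1$, we set
$$
\omega_s(y)=\Big(1+\frac{|y|^2}{s^2}\Big)^{-\frac{d-1+\alpha}2}(1+|y|^2)^{-\frac12},
\qquad W_s(x,t)=\int\omega_s(y-x)\,d\mu_t(y).
$$
The following estimates are proved in the appendix.

\begin{lemma}\label{lem:weight}
For $\phi=\omega_s$ and for $\phi=\chi(\cdot/s)$, we have
$|\phi|+|\nabla\phi|+|\Da\phi|\le C\omega_s/s$. For $s\le r\le1$, with balls
centered at $x$,
\begin{equation}\label{W}
\begin{gathered}
\int_{B_r}|\Da u|\le Cr^{1-\alpha}W_r,\qquad \rho(B_r)\le CW_r\le Cr^{d-1},\\
W_r\le(r/s)^{d-1+\alpha}W_s .
\end{gathered}
\end{equation}
\end{lemma}

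We say that $(x,s)$ is a {\it peak} at time $t$ if
\begin{equation}\label{peak}
\mu_t(B_s(x))\ge c_1\big(s^{d-\alpha}+W_s(x,t)\big),
\end{equation}
where $c_1$ is fixed by the next lemma.

\begin{lemma}\label{lem:peak}
There is $c_1\in(0,1)$ with the following property. If $(x,t_0)\in\Sigma$ and
$t_0\in[t_1,t_2]$, there are arbitrarily small $s$ such that $(x,s)$ is a peak at
every time $t$ with $|t-t_0|\le c_1s$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:smooth}, $\mu_{t_0}(B_r(x))\ge m_*r^{d-\alpha}$ for all
$r$. Hence $f(r)=r^{1/2-d}\mu_{t_0}(B_r(x))$ tends to $+\infty$ as $r\to0$. There
are thus arbitrarily small $r$ such that $f\le2f(r)$ on $[r,1]$. Let $s=2r$.
Summing over dyadic annuli and using $\alpha>1/2$, we get
$$
W_s(x,t_0)\le C\sum_{k\ge0}2^{k(1/2-\alpha)}\mu_{t_0}(B_r(x))+Cr^{d-1+\alpha}
\le C\mu_{t_0}(B_r(x)).
$$
We use \eqref{id} and \eqref{quad} with $b=0$ for the two functions of
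Lemma~\ref{lem:weight}; for $\omega_s$ this is justified by truncation. In both
cases $|\frac d{dt}\int\phi(\cdot-x)\,d\mu_t|\le CW_s(x,t)/s$. For
$|t-t_0|\le cs$ with $c$ small, it follows that $W_s(x,t)\le2W_s(x,t_0)$ and
$\mu_t(B_s(x))\ge\frac12\mu_{t_0}(B_r(x))$. This gives \eqref{peak}.
\end{proof}

We now fix the time $t$ and omit it. If $(x,s)$ is a peak, then
$m_{2s}(x)\ge c$. For $r\ge2s$, Proposition~\ref{prop:decay} shows that either
$m_r(x)>m_*$ or $m_r(x)\ge c/C_0$. Since $\mu\le C\rho+C\,dx$, we conclude that
\begin{equation}\label{low}
C\rho(B_r(x))\ge\mu(B_r(x))\ge c\,r^{d-\alpha}\qquad\mbox{for }s\le r\le r_0 .
\end{equation}

Let $\bar u(x)$ be the limit of the mean values of $u$ on $B_r(x)$ as $r\to0$. It
exists $\Hm^{d-1}$-a.e., hence $\rho$-a.e., and Vol'pert's chain rule gives
$\frac12\nabla|u|^2=(\nabla u)\bar u$; see \cite[Section 3.10]{AFP}. By the
definition of $\U$,
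\begin{equation}\label{son}
N(\bar u,1)\,\rho=-\Da u\,dx,\qquad\qquad \rho\le C\mu+|\Da u|\,dx .
\end{equation}
Here $N(p,1)$ is the product of the matrix $N$ with the vector
$(p,1)\in\R^{d+1}$.

\subsection{Geometry of flat peaks}
Let $0<\eta\le1$. A peak $(x,s)$ is called {\it flat up to $R$} if
\begin{equation}\label{flat}
E(B_r(x))\le\eta^2r^{d+2-3\alpha}
\end{equation}
for all $r\in[s,R]$. In the next lemma the constants do not depend on $\eta$.

\begin{lemma}\label{lem:one}
There is $L\ge2$ with the following property. Let $(x,s)$ be a peak which is flat
up to $R$, with $Ls\le R\le r_0$. Then
$$
|\nu_{B_R(x)}-A|\le C(s^{1-\alpha}+\eta R^{1-\alpha}),\qquad
A\equiv k\,e\otimes(e,-e\cdot p),
$$
where $|e|=1$, $c\le|k|\le1$, and $p$ lies in the closed convex hull of the
essential range of $u$ on $B_s(x)$. The quantities $e,k,p$ do not depend on $R$.
\end{lemma}

\begin{proof}
Take $x=0$ and write $\nu_r=\nu_{B_r}$. By \eqref{E}, we have
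$|\nu_r-\nu_{r'}|^2\rho(B_r)\le8E(B_{r'})$ for $r\le r'$. We use this with
$r'\le2r$, together with \eqref{low} and \eqref{flat}, and we sum a geometric
series. For $s\le r\le R$, this gives
\begin{equation}\label{tilt}
|\nu_r-\nu_s|\le C\eta r^{1-\alpha},\qquad
\int_{B_r}|N-\nu_s|\,d\rho\le C\eta r^{1-\alpha}\rho(B_r).
\end{equation}
It remains to show that $|\nu_s-A|\le Cs^{1-\alpha}$. Write $\nu_s=(H,\xi)$ with
$\xi\in\R^d$. Since $E(B_s)<\rho(B_s)$, we have $\U(B_s)\ne0$, so $H$ is
symmetric.

\medskip
{\it Step 1: the speed.} Let $p=\rho(B_s)^{-1}\int_{B_s}\bar u\,d\rho$. By
\eqref{peak} and \eqref{low}, $W_s\le C\rho(B_s)$. We integrate the identity in
\eqref{son} over $B_s$ and use \eqref{W} and \eqref{tilt}. We get
$$
|Hp+\xi|\le Cs^{1-\alpha}.
$$
Since $|\nu_s|=1$ and $|p|\le M$, it follows that $|H|\ge c$.

\medskip
{\it Step 2: the rank.} Choose coordinates in which $H$ is diagonal, with entries
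$|k_1|\ge|k_2|\ge\dots$. Let $k=k_1$ and let $e$ be the first basis vector. It
suffices to prove that $|k_2|\le Cs^{1-\alpha}$ when $d\ge2$.

By \eqref{W}, $\rho(B_{Ls})\le CL^{d-1+\alpha}\rho(B_s)$. We can therefore fix
$L$ so large that the function $\phi=\chi(\cdot/2s)-(2/L)^d\chi(\cdot/Ls)$
satisfies $\int\phi\,d\rho\ge\rho(B_s)/2$. It is radial with zero integral, so
$\phi=\dv Y$ for some $Y\in C_c^\infty(B_{Ls})$ with $|\nabla Y|\le C$.

Write $\partial_ju_i=k_i\delta_{ij}\rho+\mathcal E_{ij}$. By \eqref{tilt},
$|\mathcal E|(B_{Ls})\le Cs^{1-\alpha}\rho(B_s)$. For $i\ne j$, the identity
$\partial_j\partial_iu_i=\partial_i\partial_ju_i$ reads
$$
k_i\,\partial_j\rho=\partial_i\mathcal E_{ij}-\partial_j\mathcal E_{ii}.
$$
For each $j$, we choose $i\in\{1,2\}\setminus\{j\}$ and test with $Y_j$. Summing
over $j$, we obtain $|k_2|\int\phi\,d\rho\le Cs^{1-\alpha}\rho(B_s)$, as
required.
\end{proof}

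\begin{lemma}\label{lem:two}
One can fix $\eta$, $r_0$ and $\delta\le\min\{1/L,1/40\}$ so that the following
holds. Let $(x_1,s_1)$ and $(x_2,s_2)$ be peaks, and let $R=|x_1-x_2|$. Assume
that $s_i\le\delta R$, that $8R\le r_0$, and that both peaks are flat up to $8R$.
Then their directions $e_1,e_2$ satisfy
$$
\min_\pm|e_1\pm e_2|\le\frac14\qquad\mbox{and}\qquad
|e_1\cdot(x_2-x_1)|\le\frac R4 .
$$
\end{lemma}

\begin{proof}
Set $\lambda=\eta+\delta^{1-\alpha}+r_0^\alpha$. The constants below do not depend
on $\lambda$, which is taken small.

\medskip
{\it Step 1: the two peaks have almost the same speed.} Let $B=B_{6R}(x_1)$; it
is contained in both balls $B_{8R}(x_i)$. By Lemma~\ref{lem:one}, \eqref{flat}
and the Cauchy--Schwarz inequality, every ball $B'\subset B$ satisfies
\begin{equation}\label{NA}
\int_{B'}|N-A_i|\,d\rho\le C\lambda R^{1-\alpha}\big(R^{d-\alpha}+\rho(B')\big),
\qquad i=1,2 .
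\end{equation}
Taking $B'=B$ and using \eqref{low}, we get
$|A_1-A_2|\le C\lambda R^{1-\alpha}$. This proves the first assertion. Put
$e=e_1$. Since $A_2(p_2,1)=0$, we also get
\begin{equation}\label{speed}
|e\cdot(p_2-p_1)|\le C\lambda R^{1-\alpha}.
\end{equation}
Let $P$ be the orthogonal projection onto $e^\perp$. We have $PA_1=0$ and
$\rho(B)\le CR^{d-1}$, so \eqref{NA} gives
$|\nabla Pu|(B)\le C\lambda R^{d-\alpha}$. By the Poincar\'e inequality, there is
$b\in\R^d$ such that
\begin{equation}\label{tan}
e\cdot b=e\cdot p_1,\qquad\int_B|P(u-b)|\,dx\le C\lambda R^{d+1-\alpha}.
\end{equation}

{\it Step 2: an almost empty ball.} Suppose that the second assertion fails.
Changing the sign of $e$ does not change $A_1$, so we may assume that
$e\cdot(x_2-x_1)>R/4$. Let $g$ be a concave function on $B_6$ with
$$
\nabla g(y)=R^{\alpha-1}\big(u(x_1+Ry)-b-Ry/t\big).
$$
The last term contributes $O(\lambda)$. Write $y=(y',\zeta)$ with
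$\zeta=e\cdot y$. By \eqref{speed} and the location of $p_1,p_2$, there are
points of differentiability $y_i=(y_i',\zeta_i)$ of $g$ such that $|y_i'|\le2$ and
$$
\zeta_1\le\tfrac1{40},\quad\zeta_2\ge\tfrac9{40},\qquad
\partial_\zeta g(y_1)\le C\lambda,\quad\partial_\zeta g(y_2)\ge-C\lambda .
$$
By \eqref{tan}, we can choose heights $a_1\in(\frac1{40},\frac2{40})$,
$a_2\in(\frac4{40},\frac6{40})$ and $a_3\in(\frac8{40},\frac9{40})$ such that
$\int_{|y'|<4}|\nabla_{y'}g(y',a_j)|\,dy'\le C\lambda$. By \eqref{conc} in
dimension $d-1$, each $g(\cdot,a_j)$ oscillates by at most $C\lambda$ on
$\{|y'|\le2\}$; this is trivial if $d=1$. For $i<j$, concavity in $\zeta$ gives
$$
g(y_1',a_j)-g(y_1',a_i)\le C\lambda,\qquad g(y_2',a_j)-g(y_2',a_i)\ge-C\lambda .
$$
So $g$ is within $C\lambda$ of one and the same constant on the three discs. By
concavity in $\zeta$, this remains true on $\{|y'|\le2,\ a_1\le\zeta\le a_3\}$.
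Let $B'=B_{R/20}(x')$, where $x'=x_1+Re/8$. From \eqref{conc} and \eqref{mu}, we
deduce
\begin{equation}\label{empty}
|u-b|\le C\lambda R^{1-\alpha}\ \mbox{ on }B',\qquad
\mu(B')\le C\lambda R^{d-\alpha}.
\end{equation}

{\it Conclusion: the diffusion forbids such a ball.} On $B'$ we have
$|A_1(\bar u,1)|\le|e\cdot(\bar u-b)|\le C\lambda R^{1-\alpha}$. Hence
\eqref{son}, \eqref{NA} and \eqref{empty} give
$$
\int_{B'}|\Da u|=\int_{B'}|N(\bar u,1)|\,d\rho
\le C\lambda R^{1-\alpha}\Big(R^{d-\alpha}+\int_{B'}|\Da u|\Big).
$$
Therefore $\int_{B'}|\Da u|\le C\lambda R^{d+1-2\alpha}$. Let
$\phi=\psi(20(\cdot-x')/R)$. By \eqref{ipp} and \eqref{psi},
$$
-C\lambda R^{d-2\alpha}\le\int\Da\phi\,d\mu
\le R^{-\alpha}\big(C\mu(B')-c\,\mu(B_R(x_1))\big).
$$
Thus $\mu(B_R(x_1))\le C\lambda R^{d-\alpha}$. For small $\lambda$, this
contradicts \eqref{low}.
\end{proof}

\subsection{A packing estimate}
Let $q=\max\{d-1,\,d+2-4\alpha\}$, so that $q=d-1$ if $\alpha\ge3/4$.

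\begin{prop}\label{prop:pack}
There is $s_0>0$ with the following property. Let $(x_i,s_i)$ be peaks at time
$t$ such that $x_i\in B_1$, $s_i\le s_0$, and $|x_i-x_j|\ge(s_i+s_j)/\delta$ for
$i\ne j$. Then
$$
\sum_is_i^q\le C\big(1+\mathcal D(t)\big).
$$
\end{prop}

\begin{proof}
Let $\ell(Q)$ denote the diameter of a dyadic cube $Q$, and let $s_0\le r_0/8$ be
the diameter of one generation. Call $Q$ {\it bad} if $\ell=\ell(Q)\le s_0$ and
\eqref{flat} fails for some $x\in Q\cap B_1$ and some $r\in(8\ell,16\ell]$. In
that case $E(B_r(x))\ge c\,\ell^{d+2-3\alpha}$ for all
$(x,r)\in Q\times[32\ell,64\ell)$. These sets are disjoint for distinct cubes.
Hence, for every $\ell_1\le s_0$,
\begin{equation}\label{bad}
\sum_{Q\ {\rm bad},\ \ell(Q)\le\ell_1}\ell(Q)^{d+2-4\alpha}
\le C\int_{B_2}\int_0^{64\ell_1}\frac{E(B_r(x))}{r^{d+1+\alpha}}\,dr\,dx
\le C\mathcal D(t).
\end{equation}

Let $Q_i$ be the largest dyadic cube containing $x_i$ such that
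$\ell(Q_i)\le s_0$ and $(x_i,s_i)$ is flat up to $8\ell(Q_i)$. The last condition
is void if $8\ell(Q_i)<s_i$. By maximality, $s_i\le16\ell(Q_i)$, and either
$\ell(Q_i)=s_0$ or $Q_i$ is bad. By \eqref{bad}, it suffices to prove that
\begin{equation}\label{cube}
\sum_{i:\,Q_i=Q}s_i^q\le C\ell(Q)^q\qquad\mbox{for each cube }Q.
\end{equation}
This is clear if the sum has one term. Otherwise, Lemma~\ref{lem:two} applies to
each pair of these peaks, which is impossible if $d=1$. For $d\ge2$, let $e$ be the
direction of one of them. Then $|e\cdot(x_i-x_j)|\le|x_i-x_j|/2$ for all pairs.
The projections of the balls $B_{s_i}(x_i)$ onto $e^\perp$ are thus disjoint, and
they lie in a disc of radius $2\ell(Q)$. So $\sum s_i^{d-1}\le C\ell(Q)^{d-1}$,
which implies \eqref{cube}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
By translation, let $B=B_1$. Fix a small $s_*\le s_0$. To each point
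$z\in\Sigma\cap(B_1\times[t_1,t_2])$ we attach a number $s\le s_*$ given by
Lemma~\ref{lem:peak}, and the space-time ball of center $z$ and radius
$(1+1/\delta)s$. By Vitali's lemma, there is a disjoint subfamily, with centers
$(x_i,\tau_i)$ and numbers $s_i$, whose fivefold dilations cover this set.

For each $t$, the pairs $(x_i,s_i)$ with $|t-\tau_i|\le c_1s_i$ satisfy the
assumptions of Proposition~\ref{prop:pack}. By Theorem~\ref{thm:exc},
$$
2c_1\sum_is_i^{q+1}=\int\sum_{i:\,|t-\tau_i|\le c_1s_i}s_i^q\;dt
\le C\int_{t_1/2}^{2t_2}\big(1+\mathcal D(t)\big)\,dt\le C .
$$
Letting $s_*\to0$, we get $\Hm^{q+1}(\Sigma\cap(B_1\times[t_1,t_2]))\le C$. The
same covering at a fixed time gives
$\Hm^q(\Sigma_t\cap B_1)\le C(1+\mathcal D(t))$. For $\alpha\ge3/4$, this proves
\eqref{size}.

It remains to prove the rectifiability when $d\ge2$ and $\mathcal D(t)<+\infty$.
Let $G_n$ be the set of those $x\in\Sigma_t\cap B_1$ for which \eqref{flat} holds
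for all $r\le r_0/n$. For $x\in G_n$, let $e(x)$ be a limit of the directions of
peaks $(x,s)$ with $s\to0$. The conclusions of Lemma~\ref{lem:two} hold, with these
directions, for any two points of $G_n$ at distance at most $r_0/(8n)$. As in the
previous proof, each subset of $G_n$ of this diameter lies on a Lipschitz graph.
For every $\ell_1$, the points of $\Sigma_t\cap B_1$ outside $\bigcup_nG_n$ are
covered by bad cubes of diameter at most $\ell_1$. The integral in \eqref{bad}
tends to zero with $\ell_1$, so these points form an $\Hm^{d-1}$-null set.
\end{proof}

\section{Qualitative study of shocks for $0<\alpha<1$}\label{sec:shock}

Let $z_0=(x_0,t_0)\in J$. As $r\to0$, the functions $u(z_0+r\,\cdot)$ converge in
$L^1_{loc}$ to a function taking two distinct values $u_\pm$ on the two sides of a
hyperplane. The limit is a weak solution of the nonviscous equation, and its space
gradient is symmetric and non-positive. It is therefore equal to $u_\pm$ on
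$\{\pm(e\cdot x-\sigma t)>0\}$, where
\begin{equation}\label{RH}
u_--u_+=ae,\qquad a>0,\qquad|e|=1,\qquad\sigma=\tfrac12\,e\cdot(u_++u_-).
\end{equation}
In this section, constants may depend on $a$ and $t_0$. The parameters $L$,
$\delta$ and $\eta$ are chosen anew.

\subsection{Separation of the two states}

\begin{lemma}\label{lem:phase}
For every $\eta>0$, there is a neighborhood of $z_0$ and a Lipschitz function
$\zeta$ on it such that $\zeta(z_0)=0$, $|D\zeta-(e,-\sigma)|\le\eta$ a.e., and
$|u-u_\pm|\le\eta$ a.e. in $\{\pm\zeta>0\}$.
\end{lemma}

\begin{proof}
{\it Step 1: an approximate Hopf--Lax formula.} Take $x_0=0$. If $h$ is a potential
of $u$, set
$$
F(x,t)=\int\big(h(x+y,t)-h(x,t)-h(y,t)+h(0,t)\big)K(y)\,dy .
$$
Then $F$ is continuous, $\nabla F=-\Da u$, $F(0,t)=0$, and
$|F(x,t)-F(x',t)|\le C|x-x'|^{1-\alpha}$. Define $F^\eps$ from $\ue$ in the same
way. We normalize the potential of $\ue$ by
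$$
h^\eps_t+\tfrac12|\nabla h^\eps|^2=F^\eps+\eps\Delta h^\eps,\qquad h^\eps(z_0)=0 .
$$
The functions $h^\eps$ and $F^\eps$ converge locally uniformly. The limit $h$ is a
potential of $u$, and it is a locally Lipschitz viscosity solution of
$h_t+\frac12|\nabla h|^2=F$. For $z=(x,t)$, $|p|\le M$ and small $s>0$, set
$$
I(z,p,s)=h(x-sp,t-s)+\frac s2|p|^2+\int_{t-s}^tF(x,\tau)\,d\tau-h(x,t).
$$
In the backward cone of vertex $z$, slope $M$ and height $s$, the function $F$
differs from $F(x,\cdot)$ by $O(s^{1-\alpha})$. The comparison principle in cones
\cite{CL} and the Hopf--Lax formula give
\begin{equation}\label{HL}
\Big|\min_{|p|\le M}I(z,p,s)\Big|\le Cs^{2-\alpha}.
\end{equation}

{\it Step 2: only two values occur near $z_0$.} With $z'=z-s(p,1)$, we have
$$
I(z,p,s)+I(z',p',s)=I\Big(z,\frac{p+p'}2,2s\Big)+\frac s4|p-p'|^2+O(s^{2-\alpha}).
$$
Let $h$ be differentiable at $z$. Set $p_0=\nabla h(z)$ and $s_j=2^{j-n}s$ for
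$0\le j\le n$. Given $p_j$, let $p'$ minimize $I(z-s_j(p_j,1),\cdot,s_j)$, and let
$p_{j+1}=(p_j+p')/2$. By \eqref{HL}, the numbers $I_j=I(z,p_j,s_j)$ satisfy
$$
I_j\ge-Cs_j^{2-\alpha},\qquad
I_{j+1}+s_j|p_{j+1}-p_j|^2\le I_j+Cs_j^{2-\alpha}.
$$
Hence $|I_j|\le|I_0|+Cs_j^{2-\alpha}$ and
$|p_n-p_0|\le C(|I_0|/s_0)^{1/2}+Cs^{(1-\alpha)/2}$. By differentiability,
$I_0=o(s_0)$ as $n\to\infty$. Since $I$ is $Cs$-Lipschitz in $p$, we obtain
$$
|I(z,\nabla h(z),s)|\le Cs^{1+(1-\alpha)/2}.
$$
By continuity, the same bound holds for $I(z_0,p,s)$ if $p$ is a limit of values
$\nabla h(z)$ with $z\to z_0$. On the other hand, as $s\to0$, the function
$h(z_0+s\,\cdot)/s$ converges to $\min_\pm(u_\pm\cdot x-\frac t2|u_\pm|^2)$.
Therefore $I(z_0,p,s)/s\to\frac12\min_\pm|p-u_\pm|^2$. It follows that $p=u_+$ or
$p=u_-$.

\medskip
{\it Conclusion.} For any small $\eta'>0$, there is a ball around $z_0$ in which
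$u$ is a.e. within $\eta'$ of $u_+$ or of $u_-$. The indicator of the first set is
a Lipschitz function of $u$, so this set has finite perimeter. Almost every point
of its reduced boundary belongs to $J$, with traces within $\eta'$ of $u_\pm$. By
\eqref{RH} at such points, the inner normal is within $C\eta'$ of the direction of
$(e,-\sigma)$. The indicator is thus non-decreasing along every vector whose angle
with $(e,-\sigma)$ is at most $\pi/2-C\eta'$. Near $z_0$, the set is therefore an
epigraph $\{e\cdot x>g(x',t)\}$, where $x'\in e^\perp$ and $g-\sigma t$ is
$C\eta'$-Lipschitz. The graph contains $z_0$, since both sets have density $1/2$
there. We take $\zeta=e\cdot x-g$.
\end{proof}

Since $u$ is continuous in time with values in $L^1_{loc}$, the bounds on
$|u-u_\pm|$ hold at every time.

\subsection{Proof of Theorem~\ref{thm:shock}}
We work in the neighborhood given by Lemma~\ref{lem:phase}, on the side
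$\{\zeta>0\}$; the other side is symmetric. Let $\mathcal S=\{\zeta=0\}$. We have
$e\cdot u_+-\sigma=-a/2$, so for small $\eta$
\begin{equation}\label{trans}
-a\le\zeta_t+u_+\cdot\nabla\zeta\le-a/4 .
\end{equation}
For $z\in\mathcal S$ and small $\tau>0$, set
$$
z^\tau=z-\tau(u_+,1),\qquad f(z,\tau)=m_{\delta\tau}(z^\tau).
$$
The map $(z,\tau)\mapsto z^\tau$ is a bi-Lipschitz parametrization of
$\{\zeta>0\}$ near $z_0$, and $a\tau/4\le\zeta(z^\tau)\le a\tau$. In Steps 1 and 2,
constants do not depend on $L,\delta,\eta$.

\medskip
{\it Step 1: smallness propagates up to the shock.} Assume $L\ge8$,
$\delta\le a/100$ and $\eta L^2\le\delta$. Let $L\le\ell\le L^2$, $r=\delta\tau$ and
$z^\tau=(x,t)$. For $t-(\ell-1)\tau\le t'\le t$, we use \eqref{id} with $b=u_+$ and
$$
\phi(y,t')=\chi\Big(\frac w{2r+2\eta(t-t')}\Big),\qquad w=y-x+(t-t')u_+ .
$$
The denominator lies in $[2r,4r]$, and $|u-u_+|\le\eta$ for $|w|<a\tau/8$. Since
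$\chi$ is radially non-increasing and constant on $B_{1/2}$, we have
$\phi_{t'}+u_+\cdot\nabla\phi\le-\eta|\nabla\phi|$. By \eqref{quad}, this absorbs
the quadratic term in \eqref{id}. Moreover
$|\nabla\Da\phi|\le Cr^d(r+|w|)^{-d-1-\alpha}$, so \eqref{ipp} gives
$$
\Big|\int\Da\phi\,d\mu_{t'}\Big|\le C\big(\eta r^{d-1-\alpha}+r^d\tau^{-1-\alpha}\big).
$$
Integrating in time and multiplying by $r^{\alpha-d}$, we get
$$
f(z,\tau)\le Cm_{8r}(z^{\ell\tau})+CL^2(\eta/\delta+\delta^\alpha).
$$
If $f(z,\ell\tau)\le m_*$, the first term is at most $CL^{-\gamma}m_*$ by
Proposition~\ref{prop:decay}. We fix $L$ large, then take any small $\delta$, and
then a small $\eta$, so that the right-hand side is at most $m_*$. By iteration,
\begin{equation}\label{prop}
f(z,\tau_1)\le m_*\quad\Longrightarrow\quad
f(z,\tau)\le m_*\ \mbox{ for all }\tau\le\tau_1/L .
\end{equation}

{\it Step 2: smallness holds at most points.} Let $\mathcal B_R$ be the space-time
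ball of small radius $R$ centered at $z_0$, and let $\tau\ll R$. Let $\chi_R$ be a
cut-off function equal to $1$ on $\mathcal B_{2R}$ and supported in
$\mathcal B_{4R}$. Let $\tilde\zeta$ be a mollification of $\zeta$ with
$|\tilde\zeta-\zeta|\le a\tau/100$. Let $\Phi$ be smooth and non-decreasing, with
$\Phi=0$ on $(-\infty,a/20]$, $\Phi'\ge1$ on $[a/10,4a]$, and $\Phi$ constant on
$[5a,+\infty)$. The function $\phi=\chi_R\,\Phi(\tilde\zeta/\tau)$ is supported in
$\{\zeta>0\}$. By \eqref{trans},
$$
\phi_t+u_+\cdot\nabla\phi+\eta|\nabla\phi|
\le C|D\chi_R|-\frac a{8\tau}\,\chi_R\,\Phi'(\tilde\zeta/\tau).
$$
We have $|\Da\phi|\le C\tau^{-\alpha}$ everywhere, and
$|\Da\phi|\le CR^d|x-x_0|^{-d-\alpha}$ for $|x-x_0|\ge8R$. Also
$\mu_t(B_{8R}(x_0))\le CR^{d-1}$. We integrate \eqref{id} in time and use
\eqref{quad}. For the layer
$\mathcal L_\tau=\mathcal B_{2R}\cap\{a\tau/8\le\zeta\le3a\tau\}$, we find
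$$
\frac1\tau\iint_{\mathcal L_\tau}d\mu_t\,dt\le C\tau^{-\alpha}R^d+C_R .
$$
If $z\in\mathcal S\cap\mathcal B_R$ and $\tau'\in[\tau,2\tau]$, the space ball of
center $z^{\tau'}$ and radius $2\delta\tau$ lies in $\mathcal L_\tau$. By Fubini's
theorem,
$$
\frac1\tau\int_\tau^{2\tau}\!\int_{\mathcal S\cap\mathcal B_R}f(z,\tau')\,d\Hm^d\,d\tau'
\le C\frac{(\delta\tau)^\alpha}\tau\iint_{\mathcal L_\tau}d\mu_t\,dt
\le C\delta^\alpha R^d+C_R\tau^\alpha .
$$
Call $z\in\mathcal S$ {\it good} if $\liminf_{\tau\to0}f(z,\tau)<m_*$ and the same
holds for the other side. By Fatou's lemma,
\begin{equation}\label{dens}
\Hm^d\big(\{z\in\mathcal S\cap\mathcal B_R:\ z\mbox{ is not good}\}\big)
\le C\delta^\alpha R^d .
\end{equation}

{\it Step 3: properties p1 and p2 near a good point.} Let $z_1$ be good. For some
small $\tau_1$, the inequality $f(z,\tau_1)<m_*$ holds at $z_1$, hence for all
$z\in\mathcal S$ near $z_1$. By \eqref{prop} and Propositions~\ref{prop:decay}
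and~\ref{prop:smooth}, every point $(x,t)\notin\mathcal S$ near $z_1$ is regular. By
\eqref{osc}, it satisfies
\begin{equation}\label{whit}
\osc_{B_s(x)}u(t)\le Cs^{1-\alpha}\Big(\frac s{|\zeta(x,t)|}\Big)^\gamma
\qquad\mbox{for }s\le c|\zeta(x,t)| ,
\end{equation}
where the constants now depend on $\delta$. For such $s$, equation \eqref{eq} shows
that the space mollification of $u$ at scale $s$ has a time derivative bounded by
$Cs^{-\alpha}$. So $u$ is uniformly of class $C^{1-\alpha}$ on the space-time balls of
radius $c|\zeta|$. Each side is a Lipschitz domain, and summing along chains of such
balls gives p2. The two traces are distinct, so $\Sigma=J=\mathcal S$ near $z_1$. By
\eqref{RH}, the normal to $\mathcal S$ is a smooth function of the traces. This
gives p1.

\medskip
{\it Step 4: property p3.} Let $z\in\mathcal S$ be near $z_1$, and let
$u_\pm,a,e,\sigma$ now refer to $z$. Set $\zeta_0=e\cdot x-\sigma t$. By p2, the
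functions $w_r=r^{\alpha-1}(u(z+r\,\cdot)-u_+)$ converge along subsequences, locally
uniformly in $\{\zeta_0>0\}$. Each limit $w$ is $C^{1-\alpha}$ up to the boundary, and
$w(0)=0$. We have
$$
\partial_tw_r+\nabla\big(u_+\cdot w_r+\tfrac12r^{1-\alpha}|w_r|^2\big)
=-\Da\big[u(z+r\,\cdot)\big].
$$
Passing to the limit and using \eqref{kappa}, we get
$$
w_t+u_+\cdot\nabla w=a\kappa_\alpha\zeta_0^{-\alpha}e\qquad\mbox{in }\{\zeta_0>0\}.
$$
The function $w^*=-\frac{2\kappa_\alpha}{1-\alpha}\zeta_0^{1-\alpha}e$ solves the same
equation, so $w-w^*$ is constant along the lines of direction $(u_+,1)$. Move two
points with the same time backward along these lines. Their distance is fixed, while
$\zeta_0\to+\infty$. By \eqref{whit}, which is inherited by $w$, the difference of the
values of $w$ at these points tends to zero. The same is true for $w^*$. Hence $w-w^*$
is constant, and it vanishes at the origin. Thus $w=w^*$ for every subsequence, which
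is p3.

\medskip
{\it Conclusion.} Let $Z_n$ be the set of points of $J$ at which $a>1/n$ and near which
p1--p3 fail. Let $z_0\in Z_n$, and take $\eta<1/(2n)$. Near $z_0$, the set $Z_n$ is then
contained in $\mathcal S$, and it contains no good point. Since $\delta$ is arbitrarily
small, \eqref{dens} shows that $Z_n$ has $d$-dimensional density zero at each of its
points. As $Z_n$ lies locally on a Lipschitz graph, Lebesgue's density theorem gives
$\Hm^d(Z_n)=0$. The proof of Theorem~\ref{thm:shock} is complete. \qed

\appendix
\section{Proofs of the technical lemmata}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
The kernel of $e^{-\tau\Da+\eps\tau\Delta}$ has a gradient of $L^1$-norm at most
$C(\eps\tau)^{-1/2}$. As in \cite{DGV}, Duhamel's formula gives a unique local solution,
which is smooth for $t>0$ and is a gradient. Hence
$\frac12\nabla|\ue|^2=\ue\cdot\nabla\ue$. For a unit vector $\xi$, the maximum principle
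applies to $\xi\cdot\ue$. So $|\ue|\le M$ and the solution is global. The function
$v=\xi\cdot(\nabla\ue)\xi$ satisfies
$$
v_t+\ue\cdot\nabla v+\Da v-\eps\Delta v=-|(\nabla\ue)\xi|^2\le-v^2,
$$
so $v\le1/t$. As in \eqref{mu}, $\|\nabla\ue(t)\|_{ul}\le C$ for $t\ge t_1/2$. Since
$\alpha<1$, we also have $\|\Da\ue(t)\|_{ul}\le C$.

It remains to bound $\eps\Delta\ue$. Let $t\ge t_1/2$. By Duhamel's formula,
$y(\tau)=\|\nabla\ue(t+\tau)\|_\infty$ satisfies
$$
y(\tau)\le C(\eps\tau)^{-1/2}
+C\int_0^\tau(\eps(\tau-s))^{-1/2}\big(y(s)+\eps^{-1}\big)\,ds .
$$
For a small $c>0$, this bounds $(\eps\tau)^{1/2}y(\tau)$ on $(0,c\eps]$. Thus
$y(c\eps)\le C/\eps$. For $t\ge t_1/2+c\eps$, it follows that
$\|\,|\nabla\ue(t)|^2\|_{ul}\le C/\eps$. Then $y(\tau)=\|\nabla^2\ue(t+\tau)\|_{ul}$
satisfies the same inequality, and $\eps\|\nabla^2\ue(t)\|_{ul}\le C$ for $t\ge t_1$.
Equation \eqref{eqe} now bounds $\|\ue_t(t)\|_{ul}$.
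\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
Let $\ell=s+|y|$. On $B_{\ell/2}(y)$ we have $|\nabla\omega_s|\le C\omega_s(y)/\ell$, and
outside $B_\ell(0)$ we have $\omega_s\le\omega_s(y)$. Hence
$$
|\Da\omega_s(y)|\le C\ell^{-\alpha}\omega_s(y)+C\ell^{-d-\alpha}\int_{B_\ell(0)}\omega_s
\le Cs^{-\alpha}\omega_s(y),
$$
because $\int_{B_\ell(0)}\omega_s\le Cs^{d-1+\alpha}\min\{\ell,1\}^{1-\alpha}$. For
$\phi=\chi(\cdot/s)$, we have
$|\Da\phi|\le Cs^{-\alpha}(1+|y|/s)^{-d-\alpha}\le Cs^{-\alpha}\omega_s$. This proves the
first assertion.

Next, $\int_{B_r(x)}|u(\cdot+y)-u|\le|y|\int_0^1\mu_t(B_r(x+\tau y))\,d\tau$. We use this
for $|y|\le1$, and the bound $|u|\le M$ for $|y|>1$. We get
$$
\int_{B_r(x)}|\Da u|\le C\int_{|y|\le1}\frac{\mu_t(B_r(x+y))}{|y|^{d-1+\alpha}}\,dy+Cr^d
\le Cr^{1-\alpha}W_r .
$$
The last step uses Fubini's theorem and the bound $W_r\ge cr^{d-1+\alpha}$, which
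follows from $\mu_t\ge d/t$. Since $\rho\le C\mu_t+|\Da u|\,dx$, we deduce that
$\rho(B_r)\le CW_r$. The bound $W_r\le Cr^{d-1}$ follows from \eqref{mu} by summing over
dyadic annuli. Finally, $\omega_r\le(r/s)^{d-1+\alpha}\omega_s$ for $r\ge s$.
\end{proof}

\end{document}
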